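\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\NN}{\mathcal N}
\newcommand{\pp}{\mathfrak p}
\newcommand{\gads}{g_{\mathrm{AdS}}}

\begin{document}

\title{Hairy Kerr--AdS black holes and the grey galaxy limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every mass $E$ and angular momentum $J$ between the Hawking--Reall threshold and the line $E=J$, the Einstein--Klein--Gordon equations are shown to have infinitely many asymptotically anti-de Sitter black hole solutions with stationary metric and exactly these charges. They converge to the grey galaxy which has been proposed as the endpoint of the superradiant instability, and their horizons are eventually larger than that of any Kerr--AdS black hole with the same charges. There is no restriction on the size of the black hole or on the fraction of the mass carried by the scalar field.
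\end{abstract}

\maketitle

\section{Introduction}

Quasinormal modes (QNMs) describe the linear response of a black hole, and they also indicate where other black holes should be sought. On Kerr--AdS spacetimes the quasinormal frequencies of a scalar field form a discrete set at every subextremal rotation speed \cite{G1}, and waves trapped near the conformal boundary produce frequencies exponentially close to the real axis \cite{G2,HS}. Normalize the cosmological constant to be $-3$, and let $\Omega$ be the angular velocity of the horizon. Under the Hawking--Reall bound $|\Omega|\leq1$ there is a globally causal Killing field \cite{HR}. Beyond this bound, a mode with azimuthal number $m$ can cross the real axis at the frequency $m\Omega$ and grow \cite{CD,Dold}. This is the superradiant instability.

A basic question is what replaces the unstable black holes. It is important in classical gravitation, and also in the AdS/CFT correspondence, where the largest horizon with mass $E$ and angular momentum $J$ should compute the entropy of the dual theory. Any pair with $E>|J|$ is expected to occur, but the Kerr--AdS family covers only part of this range.

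Kim--Kundu--Lee--Lee--Minwalla--Patel \cite{GG} proposed the following answer, which they called a \emph{grey galaxy}. The black hole sheds equal amounts of mass and angular momentum until $\Omega=1$. The remainder is stored in a distant, dilute gas revolving at the speed of light. Their construction is perturbative and coarse grained, and it uses a quantum thermal gas.

This paper realizes every grey galaxy as a limit of exact, classical black holes with the same charges. The equations to be solved are the Einstein--Klein--Gordon equations for a complex scalar field in $3+1$ dimensions,
\begin{equation}\label{eq:ekg}
\Ric(g)+3g=S:=2\Re(d\Phi\otimes d\bar\Phi)+\mu^2|\Phi|^2g,\qquad \Box_g\Phi=\mu^2\Phi .
\end{equation}
The signature is $(-,+,+,+)$. The mass of the field is written $\mu^2=\nu^2-9/4$, and the only assumption is the Breitenlohner--Freedman bound $\nu>0$. The role of the gas is played by a single trapped QNM of real frequency $m\Omega$, with $m$ large.

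\subsection{Main results}

Let
\[
\gads=-(1+R^2)\,dt^2+\frac{dR^2}{1+R^2}+R^2(d\Theta^2+\sin^2\Theta\,d\phi^2).
\]
By a \emph{hairy black hole} with azimuthal number $m$ is meant a smooth solution of \eqref{eq:ekg} on $\mathbb R_t\times(0,\infty)\times\mathbb S^2$ with the following properties.
\begin{enumerate}
\item The fields $\partial_t,\partial_\phi$ are Killing, the level sets of $t$ are spacelike, and $\Phi=ue^{im(\phi-\Omega t)}$, where $u\not\equiv0$ is independent of $(t,\phi)$.
\item The solution extends smoothly to a bifurcate Killing horizon generated by $K=\partial_t+\Omega\partial_\phi$.
\item In orthonormal frames near infinity, $g-\gads=\mathcal O(R^{-3+\varepsilon})$ and $\Phi=\mathcal O(R^{-3/2-\nu+\varepsilon})$ for every $\varepsilon>0$, along with two covariant derivatives.
\end{enumerate}
Thus the conformal boundary is the standard one and $\Phi$ satisfies Dirichlet conditions. Mass and angular momentum are the usual charges at infinity, recalled in Section \ref{subsect:charges}. Define
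\[
\mathcal W=\{(E,J):0<J<E,\ 4(E-J)^4<EJ\}.
\]
This is the region between the Kerr--AdS black holes with $\Omega=1$ and the line $E=J$.

\begin{theo}\label{theo:1}
Let $\nu>0$ and $(E,J)\in\mathcal W$. For every sufficiently large integer $m$ there exists a hairy black hole $(g_m,\Phi_m)$ with azimuthal number $m$, mass $E$, and angular momentum $J$.
\end{theo}

Given $(E,J)\in\mathcal W$, there is a unique $j_*>0$ such that $(E-j_*,J-j_*)$ are the charges of a Kerr--AdS metric $g_*$ with $\Omega=1$; see Lemma \ref{lem:thermo}. Let $\varkappa_*$ be its surface gravity. Its horizon area is
\[
A_*=2\pi\Big(\sqrt{1+16(E-J)^2}-1\Big),
\]
and $A_*/4$ is the entropy conjectured in \cite{GG}.

The boundary stress tensor $\mathfrak t(g)$ (cf.\ \cite{dHSS}) is $3/(16\pi)$ times the limit as $R\to\infty$ of the trace-free part of $R(g-\gads)$, pulled back to the cylinders $\{R=\mathrm{const}\}$. The limit is taken in the sense of distributions.

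\begin{theo}\label{theo:2}
The solutions in Theorem \ref{theo:1} can be chosen so that the following hold as $m\to\infty$.
\begin{enumerate}
\item $g_m\to g_*$ locally in $C^2$, up to and including the horizon, and
\[
\Omega_m=1+\frac{3/2+\nu}{m}+o(m^{-1}).
\]
\item Locally uniformly in the variables $x=\sqrt m\cos\Theta$ and $y=\sqrt m/R$,
\[
m|\Phi_m|\to\Big(\frac{4j_*}{\sqrt\pi\,\Gamma(1+\nu)}\Big)^{1/2}y^{3/2+\nu}e^{-(x^2+y^2)/2}.
\]
\item The horizon area is
\[
A_m=A_*-\frac{8\pi(3/2+\nu)j_*}{\varkappa_*m}+o(m^{-1}).
\]
\item The tensor $\mathfrak t(g_m)$ exists, and in the sense of distributions
\[
\mathfrak t(g_m)\to\mathfrak t(g_*)+\frac{j_*}{2\pi}\,\delta(\cos\Theta)\,(dt-d\phi)^2 .
\]
\end{enumerate}
\end{theo}

The central black hole, the limiting entropy, and the delta function on the equator are the three defining predictions of \cite{GG}. Combining these theorems with Lemma \ref{lem:thermo} gives the following.

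\begin{cor}
Let $\nu>0$.
\begin{enumerate}
\item Each $(E,J)\in\mathcal W$ is attained by infinitely many hairy black holes, no two of which are isometric.
\item Every Kerr--AdS black hole with $\Omega>1$ has the same charges as infinitely many hairy black holes of strictly larger horizon area.
\item For each $E>0$ and every $J<E$ sufficiently close to $E$, there are hairy black holes with charges $(E,J)$ but no Kerr--AdS black hole. The fraction $j_*/E$ of the mass carried by the hair tends to one as $J\to E$.
\end{enumerate}
\end{cor}

These are statements about stationary metrics. It is not shown that the time evolution follows the sequence $g_m$, nor that $A_*$ bounds the area of every black hole with charges $(E,J)$. Since $\Omega_m>1$, each solution is expected to be unstable to modes of higher azimuthal number, cf.\ \cite{GHIW}. This is consistent with Theorem \ref{theo:2}(3), by which each $g_m$ with $m$ large has less entropy than all sufficiently late members of the sequence.

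The small parameter in the proof is $1/m$. The scalar field has total energy close to $j_*$, but it occupies a ring of radius $\sqrt m$, where its stress tensor has size $1/m$. This alone is not enough, because a general perturbation of the metric of size $1/m$ changes the potential well holding the field by as much as the depth of the well. The crucial observation is that only the component $g(K,K)$ enters the potential to leading order, and that this component is not sourced, since $K\Phi=0$. A Liouville theorem then gives the required gain.

\subsection{Relation to previous works}

Rotating AdS black holes with synchronized scalar hair were found perturbatively and numerically by Dias--Horowitz--Santos \cite{DHS}, for the lowest mode in five dimensions. Their vacuum analogues, the black resonators, were found numerically by Dias--Santos--Way \cite{DSW}. The picture of a cascade to ever higher $m$ comes from \cite{DHS,NSW}; see \cite{Ch} for numerical evolutions. The scaled coordinates used below are essentially those of \cite{GG}, where condensates in one mode of large angular momentum are also discussed at the level of thermodynamics. The contribution here is the construction of exact solutions and the proof of their asymptotics.

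The closest rigorous result is that of Chodosh--Shlapentokh-Rothman \cite{CSR}, who constructed asymptotically flat black holes with small scalar hair bifurcating from Kerr; such solutions had been found numerically in \cite{HeR}. With a negative cosmological constant, Zheng \cite{Zh} constructed small hair in spherical symmetry, and Chru\'sciel--Delay--Klinger \cite{CDK} constructed stationary black holes with matter near static vacuum ones. Linear modes annihilated by $K$ were found on Kerr--AdS by Dold \cite{Dold} and Graf \cite{Graf}. In all of these theorems the hair is small or infinitesimal.

The use of complex metrics follows \cite{CDK}, and ellipticity on stationary axisymmetric tensors was exploited in \cite{AKW}. The invertibility of the linearized Einstein operator is deduced from a mode stability theorem of Graf--Holzegel \cite{GH}, by an argument in the spirit of Wald \cite{Wald}.

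\section{Preliminaries}

\subsection{Admissible tensors}\label{subsect:admissible}

Let $\NN=\mathbb R^2\times\mathbb S^2$, with polar coordinates $(\rho,\vartheta)$ on the first factor and spherical coordinates $(\Theta,\psi)$ on the second. The sets $\{\rho=0\}$ and $\{\sin\Theta=0\}$ are called the horizon and the axis. Fix a smooth positive function $s$ of $\rho^2$ which equals $1/\rho$ for large $\rho$. Then $\NN$ is the interior of a compact manifold with boundary $\{s=0\}$.

On $\mathbb R_\tau\times(0,\infty)_\rho\times\mathbb S^2$ consider symmetric tensors
\[
h=h_{\tau\tau}d\tau^2+2h_{\tau\psi}d\tau\,d\psi+h_{\psi\psi}d\psi^2+h_{\rho\rho}d\rho^2+2h_{\rho\Theta}d\rho\,d\Theta+h_{\Theta\Theta}d\Theta^2
\]
whose coefficients are real functions of $(\rho,\Theta)$. The substitution $d\tau=i\,d\vartheta$ identifies $h$ with a complex tensor on $\NN\setminus\{\rho=0\}$. This identification commutes with natural differential operators, since it is a linear change of a variable on which nothing depends.

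Say that $h$ is \emph{admissible} of a given regularity if the complex tensor extends to $\NN$ with that regularity. Equivalently, admissible tensors are the complex tensors on $\NN$ fixed by a compact group $\mathsf G$. This group is generated by the rotations in $\vartheta$ and $\psi$, the \emph{flip} $(\vartheta,\psi)\mapsto(-\vartheta,-\psi)$, and the reflection $\vartheta\mapsto-\vartheta$ followed by complex conjugation. Vector fields and one-forms fixed by $\mathsf G$ are real and have only $(\rho,\Theta)$ components. They will be called \emph{horizontal}.

A smooth admissible tensor is built from $d\rho^2-\rho^2d\tau^2$, $\rho\,d\rho$, $\rho^2d\tau$ and tensors on $\mathbb S^2$, with coefficients smooth in $\rho^2$. It is therefore smooth in the Kruskal coordinates $\rho e^{\pm\tau}$. In particular, a smooth admissible metric which is nondegenerate on $\NN$ extends to a bifurcate Killing horizon, on which $\partial_\tau$ has unit surface gravity.

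\subsection{Function spaces and elliptic theory}

Let $g^+$ be a Riemannian metric on $\NN$ which is asymptotically hyperbolic, meaning that $s^2g^+$ is a smooth metric up to $\{s=0\}$ and $|ds/s|_{g^+}\to1$. Fix $\alpha\in(0,1)$, and let $C^{k,\alpha}_\delta=s^\delta C^{k,\alpha}$ and $H^k$ be the associated weighted H\"older and Sobolev spaces. They do not depend on the choice of $g^+$. The volume density behaves like $s^{-4}ds$, so $C^{2,\alpha}_\delta\subset H^2$ for $\delta>3/2$. Let $\Delta_L$ be the Lichnerowicz Laplacian.

\begin{prop}[{\cite[Theorem C, Propositions D and F]{Lee}}]\label{prop:lee}
On symmetric $2$-tensors, $\Delta_L+6$ is Fredholm of index zero $H^2\to L^2$, and also $C^{2,\alpha}_\delta\to C^{0,\alpha}_\delta$ for $0<\delta<3$. In each case its kernel is the $L^2$ kernel. The same holds for $dd^*+d^*d+6$ on one-forms, with $-1<\delta<4$.
\end{prop}

In an orthonormal frame, the indicial roots of $\Delta_L+6$ are $0,3$ on trace-free tensors tangent to the boundary, and $-1,4,(3\pm\sqrt{33})/2$ on the remaining components. Recall that a $0$-differential operator is one generated by smooth vector fields vanishing at $\{s=0\}$.

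\begin{prop}[{\cite[Section 7]{Maz}}]\label{prop:mazzeo}
Let $B$ be a first order $0$-differential operator whose coefficients vanish at $s=0$. Then every $L^2$ solution of $(\Delta_L+6+B)h=0$ is polyhomogeneous at $s=0$, and $|h|=\mathcal O(s^3)$.
\end{prop}

\subsection{Conserved charges}\label{subsect:charges}

Let $G(g)=\Ric(g)-\frac12\mathrm{Scal}(g)g-3g$. The first equation in \eqref{eq:ekg} is equivalent to
\[
G(g)=T:=2\Re(d\Phi\otimes d\bar\Phi)-\mathcal Lg,\qquad \mathcal L=g^{-1}(d\Phi,d\bar\Phi)+\mu^2|\Phi|^2 .
\]
Suppose that $G(\bar g)=0$, and write $G(\bar g+h)=G'(h)+\mathcal R_1(h)$ with $G'$ the linearization. For a Killing field $Y$ of $\bar g$, the Abbott--Deser $2$-form $\mathbb U_{\bar g}(Y,h)$ is bilinear in $(Y,\nabla Y)$ and $(h,\nabla h)$ \cite{AD}. Its flux out of a region of $\{t=0\}$ is $(8\pi)^{-1}\int G'(h)(Y,n)\,dS$, where $n$ and $dS$ are the future unit normal and the induced measure for $\bar g$. The charges of $g$ are
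\[
Q_Y(g)=\lim_{R\to\infty}\oint\mathbb U_{\gads}(Y,g-\gads),\qquad E=Q_{\partial_t},\quad J=-Q_{\partial_\phi};
\]
see \cite{HT,CN}.

Now let $g=\bar g+h$, where $\bar g-\gads=\mathcal O(R^{-3})$ and $h=\mathcal O(R^{-\delta})$ with $\delta>3/2$. Let $Y$ be a constant combination of $\partial_t,\partial_\phi$ which is Killing for $\bar g$. The fluxes of $\mathbb U_{\bar g}(Y,h)$ and $\mathbb U_{\gads}(Y,h)$ differ by $\mathcal O(R^{-\delta})$. If $G(g)(Y,n)$ is integrable, it follows that for any coordinate sphere $\Sigma$
\begin{equation}\label{eq:charges}
Q_Y(g)=Q_Y(\bar g)+\oint_\Sigma\mathbb U_{\bar g}(Y,h)+\frac1{8\pi}\int_{\text{outside }\Sigma}\big(G(g)-\mathcal R_1(h)\big)(Y,n)\,dS .
\end{equation}
Suppose that $Y$ generates a horizon of $\bar g$ with surface gravity $\varkappa$ and bifurcation sphere $\Sigma$. Then the flux through $\Sigma$ is $\varkappa/8\pi$ times the first variation of its area in the direction $h$ \cite{IW}.

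\section{Kerr--AdS spacetime}

For $\pp=(M,a)$ with $0<a<1$, set
\[
\Delta_r=(r^2+a^2)(1+r^2)-2Mr,\quad\Delta_\theta=1-a^2\cos^2\theta,\quad\varrho^2=r^2+a^2\cos^2\theta,
\]
and $\Xi=1-a^2$. In coordinates which do not rotate at infinity, the Kerr--AdS metric is
\begin{align*}
g_\pp={}&-\frac{\Delta_r}{\varrho^2\Xi^2}\big(\Delta_\theta\,dt-a\sin^2\theta\,d\phi\big)^2+\varrho^2\Big(\frac{dr^2}{\Delta_r}+\frac{d\theta^2}{\Delta_\theta}\Big)\\
&+\frac{\Delta_\theta\sin^2\theta}{\varrho^2\Xi^2}\big(a(1+r^2)\,dt-(r^2+a^2)\,d\phi\big)^2 .
\end{align*}
The four squares define an orthonormal frame $e_0,e_1,e_2,e_3$, in which $e_0\pm e_1$ are the principal null directions. If $R\cos\Theta=r\cos\theta$ and $\Xi R^2\sin^2\Theta=(r^2+a^2)\sin^2\theta$, then $g_\pp-\gads=\mathcal O(R^{-3})$ \cite{HT}. With $r_+$ the largest root of $\Delta_r$,
\[
E=\frac M{\Xi^2},\quad J=aE,\quad\Omega=\frac{a(1+r_+^2)}{r_+^2+a^2},\quad\varkappa=\frac{\Delta_r'(r_+)}{2(r_+^2+a^2)},\quad A=4\pi\,\frac{r_+^2+a^2}\Xi .
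\]

\subsection{The Hawking--Reall threshold}

Define an increasing function $\mathsf H$ by $\mathsf H(4\pi b)=\frac12\sqrt{b(1+b)}$. Thus $\mathsf H(A_*)=E-J$.

\begin{lem}\label{lem:thermo}
The Kerr--AdS family has the following properties.
\begin{enumerate}
\item Near the curve $\{\Omega=1\}$, both $(\varkappa,\Omega)$ and $(E-J,\Omega)$ are local coordinates on the space of parameters. On this curve $\varkappa=8\pi\mathsf H'(A)>0$, and $K$ is timelike for $r>r_+$.
\item $\mathcal W$ is the disjoint union of the rays $\{(E+j,J+j):j>0\}$ issuing from the black holes with $\Omega=1$. The charges of $g_\pp$ lie in $\mathcal W$ if and only if $\Omega>1$.
\item With $b=A/4\pi$,
\begin{equation}\label{eq:area}
(E-J)^2=\mathsf H(A)^2+\frac b{1+b}E^2(1-\Omega)^2,\qquad b\geq\frac{J^2}{E^2-J^2}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $\Omega-1=(1-a)(a-r_+^2)/(r_+^2+a^2)$, the curve is $\{r_+^2=a\}$ and $d\Omega\neq0$ there. Along it $2M=\sqrt a(1+a)^2$, and
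\[
E=\frac{\sqrt a}{2(1-a)^2},\quad E-J=\frac{\sqrt a}{2(1-a)},\quad\varkappa=\frac{1+a}{2\sqrt a},\quad A=\frac{4\pi a}{1-a}.
\]
Both $\varkappa$ and $E-J$ have nonzero derivative in $a$, and the formula for $\varkappa$ in terms of $\mathsf H$ follows. Furthermore,
\[
-(1+a)^2\varrho^2g_\pp(K,K)=\Delta_r(1+a\cos^2\theta)^2-\Delta_\theta\sin^2\theta\,(r^2-a)^2 .
\]
This is at least $\Delta_r-(r^2-a)^2=(1+a)^2r(r-r_+)$.

(2) Along the curve, $E-J$ takes each positive value once and $EJ=4(E-J)^4$. Since $EJ$ increases with $J$ when $E-J$ is fixed, the first statement follows. For $g_\pp$ the inequality defining $\mathcal W$ reads $2M<\sqrt a(1+a)^2$. This is equivalent to $r_+^2<a$, since $r_+$ increases with $M$.

(3) One has $E=b(1+b)/2r_+$ and $\Omega=a(1+b)/b$. This gives the mass formula $E^2=\frac14b(1+b)^2+(1+b^{-1})J^2$ of \cite{CCK}, and completing the square yields the identity. The inequality is $b\geq a^2/\Xi$.
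\end{proof}

\subsection{The family on a fixed manifold}

For the remainder of the paper fix $\nu>0$ and $(E,J)\in\mathcal W$, and write $g_*=g_{\pp_*}$. The charges and area of $g_\pp$ are now denoted $E_\pp,J_\pp,A_\pp$. Use $H=E_\pp-J_\pp$ and $\Omega$ as parameters in the box
\[
\mathcal U=\{|H-(E-J)|\leq\varepsilon_0,\ |\Omega-1|\leq\varepsilon_0\}.
\]
Here $\varepsilon_0$ is small enough that $|J-J_\pp-j_*|\leq j_*/4$ on $\mathcal U$.

Set $\tau=\varkappa t$ and $\psi=\phi-\Omega t$, so that $K=\varkappa\partial_\tau$. Choose coordinates $(\rho,\Theta)$, depending smoothly on $\pp$, which equal $(\sqrt{r-r_+},\theta)$ near the horizon and $(R,\Theta)$ near infinity. Then $g_\pp$ is a smooth admissible metric, and $s^2g_\pp$ is smooth up to $\{s=0\}$, jointly in $\pp$. Write
\[
g_\pp=-N^2d\tau^2+\gamma+X(d\psi+w\,d\tau)^2,\qquad g_\pp^+=N^2d\vartheta^2+\gamma+X\,d\psi^2,
\]
where $\gamma$ is the $(\rho,\Theta)$ block. The Riemannian metric $g_\pp^+$ is smooth and asymptotically hyperbolic. The function $w/N^2$ is smooth on $\NN$, and at infinity
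\begin{equation}\label{eq:limits}
w=\Omega/\varkappa+\mathcal O(s^3),\qquad X/N^2\to\varkappa^2\sin^2\Theta .
\end{equation}
Norms of tensors are taken with respect to $g_{\pp_*}^+$.

\section{The linearized Einstein operator}

Let $\mathcal B_gh=-\operatorname{div}_gh+\frac12d\tr_gh$, and let $D_g\xi$ be the symmetrized covariant derivative of a one-form. For $g=g_\pp+h$, the Einstein operator in the Bianchi gauge \cite{Biq} is
\begin{equation}\label{eq:gauged}
\Ric(g)+3g+D_g\mathcal B_{g_\pp}h=P_\pp h+\mathcal R(h),\qquad P_\pp=\tfrac12(\Delta_L^{g_\pp}+6).
\end{equation}
These operators preserve admissibility. For small $h$ the remainder is quadratic, and
\[
\|\mathcal R(h)\|_{C^{0,\alpha}_{2\delta}}\leq C\|h\|^2_{C^{2,\alpha}_\delta},\qquad\|\mathcal R(h)\|_{L^2}\leq C\|h\|_{C^2}\|h\|_{H^2}.
\]
The same bounds hold for $\mathcal R_1$.

\begin{lem}\label{lem:gauge}
Let $g$ be a smooth admissible metric which is $C^2$ close to $g_\pp$, and let $\xi$ be a smooth horizontal one-form with $\mathcal B_gD_g\xi=0$. If $\xi\in H^1$, then $\xi=0$. If $g=g_\pp$, it suffices that $\xi\in C^{2,\alpha}_\delta$ for some $\delta>-1$.
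\end{lem}

\begin{proof}
One has $2\mathcal B_gD_g=dd^*+d^*d-2\Ric(g)$. On horizontal forms, $dd^*+d^*d$ involves only the $(\rho,\Theta)$ block of $g$ and the volume density, both of which are real and positive. Since $-\Ric(g)(\xi,\xi)\geq c|\xi|^2$, integration by parts proves the first claim. If $g=g_\pp$, the operator agrees on horizontal forms with $dd^*+d^*d+6$ for $g_\pp^+$, and Proposition \ref{prop:lee} applies.
\end{proof}

\subsection{Fredholm property}

The operator $P_\pp$ need not be elliptic on $\NN$. However, the directions in which ellipticity fails are not seen by admissible tensors.

\begin{lem}\label{lem:fredholm}
On admissible tensors, $P_\pp$ is Fredholm of index zero $H^2\to L^2$, and also $C^{2,\alpha}_\delta\to C^{0,\alpha}_\delta$ for $0<\delta<3$. Elements of its $H^2$ kernel are polyhomogeneous and $\mathcal O(s^3)$.
\end{lem}

\begin{proof}
The bundle automorphism $I=1-iw\,d\vartheta\otimes\partial_\psi$ is smooth, commutes with $\mathsf G$, and satisfies $g_\pp(I\cdot,I\cdot)=g_\pp^+$. Both $I$ and its inverse are bounded with all derivatives. Let $\widetilde P$ be the conjugate of $P_\pp$ by $I$, and let $P^+=\frac12(\Delta_L^{g_\pp^+}+6)$. The principal part of $\widetilde P-P^+$ is determined by
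\[
g_\pp^{-1}-(g_\pp^+)^{-1}=-\frac w{N^2}\,(2i\partial_\vartheta+w\partial_\psi)\,\partial_\psi .
\]
Since $\nabla_{\partial_\psi}$ acts algebraically on invariant tensors, $\widetilde P-P^+$ agrees on admissible tensors with a first order $0$-differential operator $B$.

If $w$ is replaced near infinity by the constant $\Omega/\varkappa$, then $I$ is induced by a linear change of $(\vartheta,\psi)$, and $\widetilde P=P^+$ there on invariant tensors. By \eqref{eq:limits}, the coefficients of $B$ can therefore be taken to vanish at $s=0$. Thus $B$ is compact between the stated spaces, and Proposition \ref{prop:mazzeo} applies.

Finally, let $\Pi$ be the $L^2$ projection onto $\ker P^+$. By Proposition \ref{prop:lee} and self-adjointness, $P^++\Pi$ is invertible. It commutes with $\mathsf G$, so it is invertible on admissible tensors.
\end{proof}

\subsection{Invertibility}

\begin{prop}\label{prop:invertible}
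After decreasing $\varepsilon_0$, the operator $P_\pp$ is invertible on admissible tensors $H^2\to L^2$ and $C^{2,\alpha}_{7/4}\to C^{0,\alpha}_{7/4}$, uniformly for $\pp\in\mathcal U$. It is also invertible $C^{2,\alpha}_\delta\to C^{0,\alpha}_\delta$ for $7/4\leq\delta<3$.
\end{prop}

\begin{proof}
The operators depend continuously on $\pp$. By Lemma \ref{lem:fredholm}, it suffices to show that an admissible $h\in H^2$ with $P_{\pp_*}h=0$ vanishes. The linearized Bianchi identity and Lemma \ref{lem:gauge} give $\mathcal B_{g_*}h=0$. Hence $h$ solves the linearized Einstein equations.

\smallskip
(1) \emph{Behavior at infinity.} Write $g_*=z^{-2}(dz^2+g_z)$ in Fefferman--Graham form, so that $g_z'=\mathcal O(z)$. Integrating from $z=0$ and cutting off produces a polyhomogeneous horizontal field $Y_0=\mathcal O(z^3)$ such that $\tilde h=h-\mathcal L_{Y_0}g_*$ equals $z^{-2}\dot g_z$ near infinity, with $\dot g_z=\mathcal O(z^3)$. The tangential Einstein equations are
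\[
zg_z''-2g_z'-(\tr g_z')g_z=z\big(2\Ric(g_z)+g_z'g_z^{-1}g_z'-\tfrac12(\tr g_z')g_z'\big).
\]
Their linearization gives $z\dot g_z''-2\dot g_z'-(\tr\dot g_z')g_0=\mathcal O(z^4)$. The left side has indicial roots $0,3,6$, so
\begin{equation}\label{eq:FG}
\dot g_z=z^3k+\mathcal O(z^5)
\end{equation}
for a real tensor $k$ on the boundary, with a polyhomogeneous remainder.

\smallskip
(2) \emph{The extreme Weyl components vanish.} Let $\dot\Psi_0,\dot\Psi_4$ be the linearized extreme Weyl components in the null frame $e_0\pm e_1$, $e_2\pm ie_3$. They are gauge invariant, and they are equal by invariance under the flip. Put
\[
\tilde\alpha=\Delta_r(r^2+a^2)^{-3/2}(r-ia\cos\theta)^2\,\dot\Psi_0 .
\]
Up to constant factors, both renormalized Teukolsky quantities $\tilde\alpha^{[\pm2]}$ of \cite{GH} equal $\tilde\alpha$. The two Teukolsky equations are linear and decoupled, so $(\tilde\alpha,\tilde\alpha)$ is a solution. It is regular at the axis and at the horizon, since $h$ is smooth there.

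Part (2a) of the main theorem of \cite{GH} states that on any subextremal Kerr--AdS spacetime, a regular time-independent solution vanishes provided
\[
\tilde\alpha^{[+2]}-\overline{\tilde\alpha^{[-2]}}\to0,\qquad r^2\partial_r\big(\tilde\alpha^{[+2]}+\overline{\tilde\alpha^{[-2]}}\big)\to0\qquad(r\to\infty).
\]
To verify these conditions, observe that the first two terms in the expansion of $\dot\Psi_0$ do not change if $M$ is replaced by $0$ and $\tilde h$ by $zk$. When $M=0$, the metric $r^{-2}g_\pp$ extends evenly across $r^{-1}=0$. The isometry $(t,r,\phi)\mapsto(-t,-r,-\phi)$ fixes $e_2$ and changes the signs of $e_0,e_1,e_3$ and $zk$. Hence $r^3\dot\Psi_0$ is replaced by its complex conjugate when $r\mapsto-r$. It follows that
\[
\tilde\alpha=b_0(\theta)+ib_1(\theta)r^{-1}+\mathcal O(r^{-2})
\]
with $b_0,b_1$ real, and this expansion may be differentiated. Both conditions hold, so $\dot\Psi_0=\dot\Psi_4=0$.

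\smallskip
(3) \emph{Integration of the metric.} In this step all identities for $g_\epsilon=g_*+\epsilon\tilde h$ are understood modulo $\epsilon^2$. Since $\Psi_2\neq0$, a rotation of the frame by $\mathcal O(\epsilon)$ removes $\Psi_1$ and $\Psi_3$. Thus $g_\epsilon$ is an Einstein metric of Petrov type D.

Let $\omega=e^0\wedge e^1+ie^2\wedge e^3$ be the simple eigenform of its self-dual Weyl tensor, where $(e^i)$ is now an orthonormal coframe for $g_\epsilon$. Since $\omega$ is invariant under translations in $(t,\phi)$ and odd under the flip, $e^0,e^3$ can be taken in the span of $dt,d\phi$, and $e^1,e^2$ in the span of $dr,d\theta$. Define $\zeta=q+ip$ by
\[
\Psi_2=-M\zeta^{-3},\qquad\zeta=r-ia\cos\theta+\mathcal O(\epsilon).
\]
This is a smooth function on $\NN$.

The following facts about type D Einstein metrics are classical \cite{WP,HuS}. The form $\zeta\omega$ is conformal Killing--Yano. A real constant multiple $\xi$ of its divergence is a complex Killing field with $d\zeta=\iota_\xi\omega$, and the self-dual part of $d\xi^\flat$ is proportional to $\omega$. If $\xi$ is real, then $\Im(\zeta\omega)$ is Killing--Yano, and its square maps $\xi$ to a second Killing field $\eta$. The proofs use only the Bianchi and Ricci identities and division by $\Psi_2$, so they remain valid modulo $\epsilon^2$.

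By symmetry $\xi$ lies in the span of $\partial_t,\partial_\phi$, with coefficients depending on $(r,\theta)$. The Killing equation forces these to be constant. To see that they are real, let $\mathbf n=-z\partial_z$, and identify self-dual forms with complex covectors on $\{z=\mathrm{const}\}$ by contraction with $\mathbf n$. By \eqref{eq:FG} the conformal boundary of $g_\epsilon$ is conformally flat, so the magnetic part of the Weyl tensor is $\mathcal O(z^4)$. The self-dual Weyl tensor divided by $z^3$ therefore has a real limit. Consequently $z\zeta$ and $\iota_{\mathbf n}\omega$ have real limits, and $p$ is bounded. Since $z\nabla\zeta=z\zeta\,\mathbf n+o(1)$, the equation $d\zeta=\iota_\xi\omega$ shows that $\xi$ is real.

Write $\xi=\xi^0e_0+\xi^3e_3$. Then
\[
dq=\xi^0e^1,\qquad dp=-\xi^3e^2,\qquad\eta=p^2\xi^0e_0-q^2\xi^3e_3 .
\]
Let $(t_1,t_2)$ be the linear functions of $(t,\phi)$ dual to $(\xi,\eta)$, and set $F_1=|\zeta|^2(\xi^0)^2$ and $F_2=|\zeta|^2(\xi^3)^2$. Away from the horizon and the axis,
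\[
g_\epsilon=-\frac{F_1}{|\zeta|^2}(dt_1+p^2dt_2)^2+\frac{F_2}{|\zeta|^2}(dt_1-q^2dt_2)^2+|\zeta|^2\Big(\frac{dq^2}{F_1}+\frac{dp^2}{F_2}\Big).
\]
The components of $d\xi^\flat$ along $e^2\wedge e^0$ and $e^1\wedge e^3$ are nonzero multiples of $\partial_pF_1$ and $\partial_qF_2$. They vanish, since $d\xi^\flat$ is a combination of $\omega$ and $\bar\omega$. This is Carter's form of the metric \cite{Car}, for which the Einstein equations give
\[
F_1=q^4+c_2q^2-2c_1q+c_0,\qquad F_2=p^4-c_2p^2+2c_1'p+c_0,
\]
with $\Psi_2=-(c_1\pm ic_1')\zeta^{-3}$. Hence $c_1'=0$. Rescale $\zeta$ by a constant $1+\mathcal O(\epsilon)$ so that $\pm1$ are roots of $F_2$. Then $g_\epsilon$ is a Kerr--AdS metric with parameters $\pp(\epsilon)=\pp_*+\epsilon\dot\pp$, in which $q$ and $p$ play the roles of $r$ and $-a\cos\theta$.

\smallskip
(4) \emph{Conclusion.} The Gram determinant of $\xi,\eta$ is $-F_1F_2$, and it vanishes on the horizon and the axis. Thus $q$ equals a root of $F_1$ on the horizon, and $p$ equals a root of $F_2$ on the axis. The change of variables from $(q,p)$ to the coordinates of $g_{\pp(\epsilon)}$ is therefore generated by a smooth horizontal field $Y$ on $\NN$. At infinity $Y$ is a combination of $s\partial_s$ and $\partial_\Theta$ with bounded polyhomogeneous coefficients. Accounting also for the linear change of the Killing coordinates,
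\[
\tilde h=\partial_\epsilon g_{\pp(\epsilon)}+\mathcal L_Yg_*+Z_1^\flat\,d\tau+Z_2^\flat\,d\psi,
\]
where $Z_1,Z_2$ are constant combinations of $\partial_\tau,\partial_\psi$. Unless $Z_1=0$, the third term is discontinuous at the horizon. Unless $Z_2=0$, the fourth is discontinuous at the axis. Hence $Z_1=Z_2=0$.

Since $\tilde h$ decays, it does not change the limits \eqref{eq:limits}. Therefore
\[
\partial_\epsilon(\Omega/\varkappa)=0,\qquad\partial_\epsilon\log\varkappa+\cot\Theta\;Y^\Theta|_{s=0}=0 .
\]
Evaluating at the equator shows that $\varkappa$ and $\Omega$ are stationary, so $\dot\pp=0$ by Lemma \ref{lem:thermo}. Also $Y^\Theta|_{s=0}=0$, so $Y\in C^{2,\alpha}_\delta$ for some $\delta>-1$. Now $h=\mathcal L_{Y+Y_0}g_*$ and $\mathcal B_{g_*}h=0$. Lemma \ref{lem:gauge} gives $Y+Y_0=0$, hence $h=0$.
\end{proof}

\section{The scalar field}\label{sect:scalar}

\subsection{Scaled coordinates}

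From now on $\delta=7/4$. What matters is that $3/2<\delta<2$. Define functions on $\NN$ by
\[
x=\sqrt m\cos\Theta,\qquad y=\sqrt m\,s,\qquad\sigma=(x^2+y^2)^{1/2},\qquad W=\sigma^2/\sin^2\Theta .
\]
Then $|d\sigma|\leq Cy\leq C\sigma$, so $\sigma$ varies by a bounded factor on unit balls.

Write $\Omega=1+\lambda/m$, and put $\tilde t=\sqrt m\,t$ and $\tilde\phi=\sqrt m\,\phi$. As $m\to\infty$, the metrics $g_\pp$ converge smoothly on compact subsets of $\{y>0\}$ to
\[
g_\infty=y^{-2}(-d\tilde t^{\,2}+d\tilde\phi^2+dx^2+dy^2).
\]
On functions of $(x,y)$, its wave operator is $\Box_\infty=y^2(\partial_x^2+\partial_y^2)-2y\partial_y$. After integration in $(\vartheta,\psi)$, the volume density of $\NN$ in $\{\sigma\leq Cm^{1/4}\}$ is
\begin{equation}\label{eq:volume}
(1+o(1))\,4\pi^2\varkappa^{-1}m\,y^{-4}\,dx\,dy .
\end{equation}

Let $\mathcal C_m$ be the convex set of tuples $(h,\lambda,H,j)$ with $h$ admissible and
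\begin{equation}\label{eq:set}
\begin{gathered}
\|h\|_{C^{2,\alpha}_\delta}\leq C_1m^{-1/8},\qquad|h_{\tau\tau}|\leq\varepsilon_1\ \text{ on }\mathcal K=\{\sigma\leq L,\ y\geq L^{-1}\},\\
|\lambda|\leq\lambda_0,\qquad|H-(E-J)|\leq\varepsilon_0,\qquad j_*/2\leq j\leq2j_* .
\end{gathered}
\end{equation}
Each tuple determines $\pp\in\mathcal U$ and a metric $g=g_\pp+h$, with volume density $dv$. The first condition says that $h$ and two of its derivatives are $\mathcal O(C_1y^\delta/m)$.

The constants will be chosen in the order $\lambda_0$, $C_1$, $L$, $\varepsilon_1$, and then $m$ is taken large. Constants denoted $c,C$ never depend on $C_1,L,\varepsilon_1$ or $m$. All estimates, including $o(1)$ terms as $m\to\infty$, are uniform on $\mathcal C_m$.

\subsection{The effective potential}

If $\Phi=ue^{im\psi}$ with $u=u(\rho,\Theta)$ real, then
\[
g^{-1}(d\Phi,d\bar\Phi)=|du|_g^2+Vu^2,\qquad V=m^2g^{-1}(d\psi,d\psi).
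\]

\begin{lem}\label{lem:potential}
Given $\lambda_0$ and $C_1$, there are $L$ and $\varepsilon_1$ such that for large $m$,
\[
cy^2W-2y^2\leq V+2\lambda y^2\leq Cy^2(1+W),
\]
where $c,C$ are also independent of $\lambda_0$. On compact subsets of the half-plane $\{y>0\}$,
\begin{equation}\label{eq:Vlimit}
V=y^2(\sigma^2-2\lambda)-\varkappa^2y^4h_{\tau\tau}+o(1).
\end{equation}
\end{lem}

\begin{proof}
Let $V_\pp$ be the potential for $h=0$. Since
\[
\gads^{-1}(d\psi,d\psi)=s^2\Big(\cot^2\Theta+\frac{s^2+1-\Omega^2}{1+s^2}\Big),\qquad|d\psi|^2\leq\frac{Cs^2}{\sin^2\Theta},
\]
near infinity one has
\[
V_\pp+2\lambda y^2=y^2\big(W+\mathcal O(s)W+o(1)(1+W)\big).
\]
On a compact set $\{s\geq s_0\}$, use that $Xg_\pp^{-1}(d\psi,d\psi)=-g_\pp(\partial_\tau,\partial_\tau)/N^2$. This function equals one on the horizon, and it is positive when $\Omega=1$ by Lemma \ref{lem:thermo}. Thus on this set $V_\pp+2\lambda y^2$ and $y^2W$ are both comparable to $m^2/\sin^2\Theta$. Altogether, for some $c\in(0,1)$,
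\[
2cy^2W-y^2\leq V_\pp+2\lambda y^2\leq Cy^2(1+W).
\]

It remains to show that $|V-V_\pp|\leq cy^2(1+W)$. The first condition in \eqref{eq:set} gives
\[
|V-V_\pp|\leq CC_1y^{2+\delta}/\sin^2\Theta\leq CC_1\sigma^{\delta-2}y^2W .
\]
If $L$ is large, the second bound suffices where $\sigma\geq L$, and the first suffices where $\sigma\leq L$ and $y\leq L^{-1}$. On compact subsets of the half-plane, the vector dual to $d\psi$ with respect to $g_\pp$ is $s^2K$, up to a relative error $o(1)$. Hence $V-V_\pp=-y^4h(K,K)+o(1)$ there. This proves \eqref{eq:Vlimit}, and it gives the required bound on $\mathcal K$ if $\varepsilon_1$ is small.
\end{proof}

\subsection{The ground state}

View $\Box_g$ as an operator on $\NN$ with complex coefficients. Its imaginary part is a multiple of $\partial_\vartheta\partial_\psi$. Define
\[
\mathcal D=\Re\Box_g+f\partial_\psi^2,\qquad f=w^2/N^2=\mathcal O(s^2),
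\]
where $w,N$ refer to $g_\pp$. When $h=0$ this is the Laplace--Beltrami operator of $g_\pp^+$. In general it is a real, uniformly elliptic operator which is symmetric with respect to $dv$, and
\begin{equation}\label{eq:D}
\Box_g\Phi=(\mathcal D+m^2f)\Phi,\qquad-\mathcal Ds^\beta=\big(\beta(3-\beta)+\mathcal O(s)\big)s^\beta .
\end{equation}

For real $u=u(\rho,\Theta)$ such that $ue^{im\psi}\in H^1(\NN)$, let
\[
\mathfrak q(u)=\int\big(|du|_g^2+(\mu^2+V+2\lambda y^2)u^2\big)\,dv,\qquad\lambda'=\inf_{u\neq0}\frac{\mathfrak q(u)}{2\int y^2u^2\,dv}.
\]

\begin{lem}\label{lem:ground}
There is a unique minimizer $u\geq0$ normalized by
\begin{equation}\label{eq:normalize}
m\int y^2u^2\,dv=8\pi^2j/\varkappa .
\end{equation}
The function $\Phi=ue^{im\psi}$ satisfies
\begin{equation}\label{eq:eigen}
(\Box_g-\mu^2)\Phi=2(\lambda-\lambda')y^2\Phi .
\end{equation}
The constant $\lambda_0$ can be fixed, independently of $C_1$, so that $|\lambda'|\leq\lambda_0$. Furthermore,
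\begin{equation}\label{eq:agmon}
\int e^{2\sigma}\big(|du|^2+u^2+y^2(1+W)u^2\big)\,dv\leq C/m .
\end{equation}
\end{lem}

\begin{proof}
Taking $\beta=3/2$ in \eqref{eq:D} gives the Hardy inequality $\int|du|_g^2\,dv\geq\int(9/4-Cs)u^2\,dv$. For large $m$ one has $Cs\leq\nu^2/4+y^2$. Together with Lemma \ref{lem:potential}, this shows that
\begin{equation}\label{eq:coercive}
\mathfrak q(u)\geq c\int\big(|du|^2+u^2+y^2Wu^2\big)\,dv-3\int y^2u^2\,dv .
\end{equation}
Thus $\lambda'\geq-3/2$. A fixed test function of $(x,y)$ gives $\lambda'\leq C$ with $C$ independent of $\lambda_0$, and this determines $\lambda_0$.

Since $y\to0$ at infinity, the inclusion $H^1\subset L^2(y^2dv)$ is compact, so a minimizer exists. Its absolute value is also a minimizer, and is positive off the axis by the strong maximum principle. The minimizer is therefore unique up to scaling, and \eqref{eq:eigen} is its Euler--Lagrange equation.

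For fixed $m$ the function $\sigma$ is bounded. Testing the equation against $e^{2\sigma}u$ gives
\[
\mathfrak q(e^\sigma u)=\int\big(2\lambda'y^2+|d\sigma|_g^2\big)e^{2\sigma}u^2\,dv\leq C\int y^2e^{2\sigma}u^2\,dv .
\]
Apply \eqref{eq:coercive} to $e^\sigma u$. Since $W\geq\sigma^2$, the part of the last integral where $\sigma$ exceeds a large constant can be absorbed. The rest is at most $C/m$ by \eqref{eq:normalize}.
\end{proof}

Let $S$ and $T$ be formed from $g$ and this function $\Phi$. In particular,
\[
S=2m^2u^2\,d\psi^2+2\,du^2+\mu^2u^2g
\]
is admissible. Let $\mathcal G=\{\sigma\leq m^{1/4}\}$; this set shrinks to the equator of the conformal boundary as $m\to\infty$. By \eqref{eq:normalize}, \eqref{eq:agmon} and Lemma \ref{lem:potential},
\begin{equation}\label{eq:concentration}
\begin{gathered}
\|S-2m^2u^2d\psi^2\,1_{\mathcal G}\|_{L^1}+\|T-2m^2u^2d\psi^2\,1_{\mathcal G}\|_{L^1}+\|\mathcal L\|_{L^1}\leq C/m,\\
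\int_{\mathcal G}2m^2s^2u^2\,dv=16\pi^2j/\varkappa+o(1).
\end{gathered}
\end{equation}

\begin{lem}\label{lem:source}
The $C^{0,\alpha}$ norm of $S$ on a unit ball is at most $Cm^{-1}y^2e^{-c\sigma}$ if the center lies in $\mathcal G$, and at most $Cm^{-1}s^2$ otherwise. In particular,
\[
\|S\|_{C^{0,\alpha}_\delta}\leq Cm^{-1/8}.
\]
For fixed $m$ and any $\beta<3/2+\nu$, the function $\Phi$ is bounded in $C^{2,\alpha}_\beta$, uniformly on $\mathcal C_m$.
\end{lem}

\begin{proof}
(1) Near $\mathcal G$, equation \eqref{eq:eigen} is a uniformly elliptic equation for $u$ on unit discs of the hyperbolic metric $y^{-2}(dx^2+dy^2)$. Its zeroth order coefficient is bounded by $C(1+\sigma^4)$. By \eqref{eq:volume} and \eqref{eq:agmon}, the $L^2$ norm of $u$ on such a disc is at most $Cm^{-1}ye^{-c\sigma}$. Interior $W^{2,p}$ estimates lose only a power of $1+\sigma$, so after decreasing $c$,
\begin{equation}\label{eq:pointwise}
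\|u\|_{C^{1,\alpha}}\leq Cm^{-1}ye^{-c\sigma}.
\end{equation}
Since $m^2|d\psi|^2\leq Cmy^2$, this proves the bound in $\mathcal G$.

(2) Fix $\beta\in(3/2,3/2+\nu)$. By \eqref{eq:D}, equation \eqref{eq:eigen} reads
\begin{equation}\label{eq:eigenD}
\big(-\mathcal D+\mu^2-m^2f+2(\lambda-\lambda')y^2\big)\Phi=0 .
\end{equation}
Since $\beta(3-\beta)+\mu^2>0$, the function $s^\beta$ is a strict supersolution in $\{s\leq s_1\}$, where $s_1=c_\beta/m$ and $c_\beta$ is small.

Consider first a unit ball in $\NN$ centered outside $\mathcal G$ at a point with $s\geq cs_1$. The $L^2$ norm of $\Phi$ there is $\mathcal O(m^{-\infty})$ by \eqref{eq:agmon}, and the potential in \eqref{eq:eigenD} is $\mathcal O(m^2)$. The $C^{1,\alpha}$ norm of $\Phi$ is therefore $\mathcal O(m^{-\infty})$, hence at most $m^{-1/2}s$.

(3) By the previous steps, $|\Phi|\leq Cm^{-1/2}s_1$ on $\{s=s_1\}$. Both $\Phi$ and $s^\beta$ belong to $H^1$. The weak maximum principle, applied to the real and imaginary parts of $\Phi$, gives
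\[
|\Phi|\leq Cm^{-1/2}s_1(s/s_1)^\beta\leq Cm^{-1/2}s\qquad(s\leq s_1).
\]
In this region the coefficients of \eqref{eq:eigenD} are bounded in $C^{0,\alpha}$ uniformly in $m$, so the same bounds hold in $C^{2,\alpha}$. This proves the bound outside $\mathcal G$ and the last statement. The weighted estimate for $S$ follows, since $m^{-1}y^\delta=m^{-1/8}s^\delta$.
\end{proof}

\section{Proof of Theorem \ref{theo:1}}

Fix a coordinate sphere $\Sigma$ away from the horizon. Given an element of $\mathcal C_m$, let $\widehat E$ and $-\widehat J$ be the right side of \eqref{eq:charges} for $Y=\partial_t$ and $Y=\partial_\phi$, with $\bar g=g_\pp$ and with $T$ in place of $G(g)$. Define $\mathcal F(h,\lambda,H,j)=(h',\lambda',H',j')$, where $\lambda'$ is as above and
\[
h'=P_\pp^{-1}\big(S-\mathcal R(h)\big),\qquad H'=H+(E-J)-(\widehat E-\widehat J),\qquad j'=j+J-\widehat J .
\]
By Proposition \ref{prop:invertible} and Lemma \ref{lem:source},
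\[
\|h'\|_{C^{2,\alpha}_\delta}\leq C_0m^{-1/8}+CC_1^2m^{-1/4},
\]
where $C_0$ does not depend on $C_1$. Fix $C_1=2C_0$, and then fix $L,\varepsilon_1$ by Lemma \ref{lem:potential}. For large $m$, the tensor $h'$ satisfies the first condition in \eqref{eq:set}. The next lemma recovers the second.

\begin{lem}\label{lem:null}
As $m\to\infty$, $h'_{\tau\tau}\to0$ on compact subsets of the half-plane $\{y>0\}$, uniformly on $\mathcal C_m$.
\end{lem}

\begin{proof}
Take any sequence of elements of $\mathcal C_m$ with $m\to\infty$, and work in the scaled coordinates. Along a subsequence, $mh'$ converges locally in $C^2$ to a tensor $k$, independent of $(\tilde t,\tilde\phi)$, with $|k|\leq CC_1y^\delta$. Also $m^{-1/2}K$ converges to the null vector $\ell=\partial_{\tilde t}+\partial_{\tilde\phi}$. Thus $\varkappa^2h'_{\tau\tau}=h'(K,K)\to k(\ell,\ell)$, and it suffices to show that $F=y^2k(\ell,\ell)$ vanishes.

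Locally $m\mathcal R(h)\to0$. Since $K\Phi=0$, \eqref{eq:pointwise} gives
\[
S(K,K)=\mu^2u^2g(K,K)\to0 .
\]
Hence $(P_\infty k)(\ell,\ell)=0$, where $2P_\infty k=-\nabla^a\nabla_ak-2k+2(\tr k)g_\infty$ is the operator of $g_\infty$.

The vector $v=y\ell$ is parallel in the $x$ and $y$ directions. For $Z$ in the span of $\partial_{\tilde t},\partial_{\tilde\phi}$ one has $\nabla_Zv=g_\infty(Z,v)\,y\partial_y$ and $\nabla_Z(y\partial_y)=-Z$. Since $v$ is null, it follows that $(\nabla^a\nabla_ak)(v,v)=\Box_\infty F-2F$. Therefore
\[
\Box_\infty F=0,\qquad|F|\leq CC_1y^\delta .
\]
Now $\Box_\infty(1+\sigma^2)=0$. Because $0<\delta<2$, the quotient $F/(1+\sigma^2)$ tends to zero as $y\to0$ and as $\sigma\to\infty$. The maximum principle gives $F=0$.
\end{proof}

\begin{lem}\label{lem:charges}
As $m\to\infty$, $\widehat E=E_\pp+j+o(1)$ and $\widehat J=J_\pp+j+o(1)$.
\end{lem}

\begin{proof}
The flux through $\Sigma$ is $\mathcal O(m^{-1/8})$. Since $2\delta>3$, the term containing $\mathcal R_1(h)$ is $\mathcal O(m^{-1/4})$. In $\mathcal G$ one has $d\psi(n)=-s(1+o(1))$, and integration against $dS$ amounts to integration over $\NN$ against $(\varkappa/2\pi)s(1+o(1))\,dv$. By \eqref{eq:concentration},
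\[
\frac1{8\pi}\int T(Y,n)\,dS=-d\psi(Y)\,j+o(1).
\]
Finally, $d\psi(\partial_t)=-\Omega$ and $d\psi(\partial_\phi)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:1}]
By Lemma \ref{lem:charges},
\begin{equation}\label{eq:update}
H'=E-J+o(1),\qquad j'=J-J_\pp+o(1).
\end{equation}
Together with Lemmas \ref{lem:ground} and \ref{lem:null}, this shows that $\mathcal F$ maps $\mathcal C_m$ into itself for large $m$. Fix such an $m$.

The set $\mathcal C_m$ is compact in $C^2\times\mathbb R^3$, and $\mathcal F$ is continuous in this topology. To see this, take a convergent sequence in $\mathcal C_m$. By Lemma \ref{lem:source}, along a subsequence the numbers $\lambda'$ converge and the functions $\Phi$ converge in $C^2_\beta$ for some $\beta>3/2$. The limit solves \eqref{eq:eigen}, satisfies \eqref{eq:normalize}, and has $u\geq0$. It is not orthogonal to the ground state of the limiting problem, so it is that ground state. Then $\widehat E,\widehat J$ converge by dominated convergence. Any limit point of the tensors $h'$ lies in $C^{2,\alpha}_\delta$ and solves the limiting linear equation, whose solution is unique.

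Schauder's theorem now provides a fixed point. There $\lambda'=\lambda$, so $\Phi$ solves the Klein--Gordon equation, and
\[
\Ric(g)+3g+D_g\mathcal B_{g_\pp}h=S .
\]
Replace $P_\pp$ by the elliptic operator from the proof of Lemma \ref{lem:fredholm}, and use \eqref{eq:D}. Since $h$ is small, this gives an elliptic system on $\NN$, so $h$ and $\Phi$ are smooth. The Klein--Gordon equation implies $\mathcal B_gS=0$. By the Bianchi identity and Lemma \ref{lem:gauge}, $\mathcal B_{g_\pp}h=0$. Hence $(g,\Phi)$ solves \eqref{eq:ekg}.

Lemma \ref{lem:source} gives the decay of $\Phi$, and it shows that $S-\mathcal R(h)\in C^{0,\alpha}_3$. By Proposition \ref{prop:invertible}, $h\in C^{2,\alpha}_{3-\varepsilon}$ for every $\varepsilon>0$. Since $h$ is small, $g$ is Lorentzian and $dt$ is timelike. By Section \ref{subsect:admissible}, the solution extends smoothly to a bifurcate horizon generated by $K=\varkappa\partial_\tau$. Finally, $\widehat E,\widehat J$ are the charges of $g$ by \eqref{eq:charges}, and they equal $E,J$ because $H'=H$ and $j'=j$.
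\end{proof}

\section{Proof of Theorem \ref{theo:2}}

Throughout this section, $h,\lambda,\pp,j,u$ refer to the fixed point found above. By \eqref{eq:update}, $\pp\to\pp_*$ and $j\to j_*$. In particular $g_m\to g_*$ in $C^2(\NN)$.

\begin{proof}[Proof of parts (1) and (2)]
By \eqref{eq:pointwise}, along a subsequence $\lambda\to\lambda_\infty$, and $mu\to U\geq0$ locally in $C^1$ on the half-plane. Lemma \ref{lem:null} and \eqref{eq:Vlimit} show that
\[
\big(-\Box_\infty+\mu^2+y^2(\sigma^2-2\lambda_\infty)\big)U=0 .
\]
By \eqref{eq:agmon}, $U$ lies in the form domain of this operator on $L^2(y^{-4}dx\,dy)$. The same estimate shows that no mass in \eqref{eq:normalize} escapes to $y=0$ or to $\sigma=\infty$. Thus $\int y^{-2}U^2\,dx\,dy=2j_*$ by \eqref{eq:volume}.

The function $U_0=y^{3/2+\nu}e^{-\sigma^2/2}$ lies in the form domain and solves the same equation with $3/2+\nu$ in place of $\lambda_\infty$. Pairing the two equations gives $\lambda_\infty=3/2+\nu$. It then follows that $\int U_0^2|d(U/U_0)|^2y^{-4}\,dx\,dy=0$, so $U$ is a multiple of $U_0$. The constant is determined by $\int y^{-2}U_0^2\,dx\,dy=\frac12\sqrt\pi\,\Gamma(1+\nu)$. Since the limit is unique, the whole sequence converges.
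\end{proof}

\begin{proof}[Proof of part (3)]
The first step is to show that
\begin{equation}\label{eq:small}
\|\mathcal R_1(h)\|_{L^1(\NN)}+\|h\|^2_{L^2(\{\rho=0\})}=o(m^{-1}).
\end{equation}
By Lemma \ref{lem:source} and \eqref{eq:volume}, $\|S\|_{L^2}\leq Cm^{-1/2}$. Proposition \ref{prop:invertible} then gives $\|h\|_{H^2}\leq Cm^{-1/2}$. By part (2), $mS\to2U^2(d\tilde\phi-d\tilde t)^2$ locally.

Let $\varepsilon>0$. On $L^2(y^{-4}dx\,dy)$, the operator $-\Box_\infty$ is essentially self-adjoint on $C_c^\infty$ and bounded below by $9/4$. Hence there is $F\in C_c^\infty(\{y>0\})$ with $\|\frac12\Box_\infty F+2y^2U^2\|\leq\varepsilon$. Put $h_0=Fy^{-2}d\psi^2$, so that $mh_0\to k=Fy^{-2}(d\tilde\phi-d\tilde t)^2$. The metrics $g_\infty+k$ are Siklos waves \cite{Sik}, for which the Einstein operator is exactly linear:
\[
G(g_\infty+k)=P_\infty k=-\tfrac12(\Box_\infty F)\,y^{-2}(d\tilde\phi-d\tilde t)^2 .
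\]
Consequently $\|\mathcal R_1(h_0)\|_{L^1}=o(m^{-1})$. By Lemma \ref{lem:source} and dominated convergence, also $\|P_\pp h_0-S\|_{L^2}\leq(C\varepsilon+o(1))m^{-1/2}$, and therefore
\[
\|h-h_0\|_{H^2}\leq(C\varepsilon+o(1))m^{-1/2}.
\]
Now $\|\mathcal R_1(h)-\mathcal R_1(h_0)\|_{L^1}\leq C\|h-h_0\|_{H^2}(\|h\|_{H^2}+\|h_0\|_{H^2})$. Moreover $h_0$ vanishes near the horizon, so the trace of $h$ there is controlled by $\|h-h_0\|_{H^2}$. Since $\varepsilon$ was arbitrary, \eqref{eq:small} follows.

Next, apply \eqref{eq:charges} with $Y=K$ and $\Sigma$ the bifurcation sphere. Here $T(K,\cdot)=-\mathcal Lg(K,\cdot)$, so $\int T(K,n)\,dS=(\varkappa/2\pi)\int\mathcal L\,(1+\mathcal O(|h|))\,dv$. This is $o(m^{-1})$, because $\int\mathcal L\,dv=0$ by the Klein--Gordon equation and $\|\mathcal L\|_{L^1}\leq C/m$. By \eqref{eq:small}, $A_m-A_\pp=o(m^{-1/2})$, and $A_m-A_\pp$ differs from the first variation of the area by $o(m^{-1})$. Thus
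\[
E-\Omega J=E_\pp-\Omega J_\pp+\frac\varkappa{8\pi}(A_m-A_\pp)+o(m^{-1}).
\]
Lemma \ref{lem:thermo} gives $E_\pp-J_\pp=\mathsf H(A_\pp)+\mathcal O(m^{-2})$ and $\varkappa=8\pi\mathsf H'(A_\pp)+\mathcal O(m^{-1})$. Hence
\[
\mathsf H(A_*)-(\Omega-1)(J-J_\pp)=\mathsf H(A_m)+o(m^{-1}).
\]
Since $J-J_\pp\to j_*$ and $m(\Omega-1)\to3/2+\nu$, this is the desired expansion.
\end{proof}

\begin{proof}[Proof of part (4)]
By averaging, it suffices to test against smooth trace-free tensors $\chi$ on the boundary which are invariant under $\partial_t$, $\partial_\phi$ and the flip. Since $0$ is an indicial root on such tensors and $1$ is not an indicial root, there is a smooth admissible tensor $\tilde\chi=s^{-2}\chi+\mathcal O(s)$ with $P_\pp\tilde\chi=\mathcal O(s^2)$.

Let $\langle\cdot,\cdot\rangle$ be the pairing defined by $g_\pp$, and let $\mathcal I(s)$ be the integral of $\langle\tilde\chi,h\rangle$ over the unit sphere at fixed $s$. Recall that $h=\mathcal O(s^{3-\varepsilon})$. For fixed $m$, Green's formula on $\{s\geq s_0\}$ gives, as $s_0\to0$,
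\[
\frac\pi\varkappa\lim_{s\to0}s^{-2}\mathcal I'(s)=\int\big(\langle\tilde\chi,S-\mathcal R(h)\rangle-\langle P_\pp\tilde\chi,h\rangle\big)\,dv_{g_\pp}.
\]
Thus $s^{-3}\mathcal I(s)$ converges to $\varkappa/3\pi$ times the right side. This shows that $\mathfrak t(g_m)$ exists, and that the pairing of $\mathfrak t(g_m)-\mathfrak t(g_\pp)$ with $\chi$ over the sphere is $\varkappa/16\pi^2$ times the right side.

Now let $m\to\infty$. Since $2\delta>3$ and $2+\delta>3$, the terms containing $h$ tend to zero. In $\mathcal G$,
\[
\langle\tilde\chi,d\psi^2\rangle=s^2\big(\chi_0+o(1)\big),\qquad\chi_0=\chi(\partial_t+\partial_\phi,\partial_t+\partial_\phi)\big|_{\Theta=\pi/2}.
\]
By \eqref{eq:concentration} the pairing converges to $j_*\chi_0$. Since $\mathfrak t(g_\pp)\to\mathfrak t(g_*)$, the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} L.~F. Abbott and S.~Deser, \emph{Stability of gravity with a cosmological constant}, Nucl. Phys. B \textbf{195} (1982), 76--96.

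\bibitem{AKW} A.~Adam, S.~Kitchen and T.~Wiseman, \emph{A numerical approach to finding general stationary vacuum black holes}, Class. Quantum Grav. \textbf{29} (2012), 165002.

\bibitem{Biq} O.~Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque \textbf{265} (2000).

\bibitem{CCK} M.~M. Caldarelli, G.~Cognola and D.~Klemm, \emph{Thermodynamics of Kerr--Newman--AdS black holes and conformal field theories}, Class. Quantum Grav. \textbf{17} (2000), 399--420.

\bibitem{CD} V.~Cardoso and \'O.~J.~C. Dias, \emph{Small Kerr--anti-de Sitter black holes are unstable}, Phys. Rev. D \textbf{70} (2004), 084011.

\bibitem{Car} B.~Carter, \emph{Hamilton--Jacobi and Schr\"odinger separable solutions of Einstein's equations}, Comm. Math. Phys. \textbf{10} (1968), 280--310.

\bibitem{Ch} P.~M. Chesler, \emph{Hairy black resonators and the AdS$_4$ superradiant instability}, arXiv:2109.06901.

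\bibitem{CSR} O.~Chodosh and Y.~Shlapentokh-Rothman, \emph{Time-periodic Einstein--Klein--Gordon bifurcations of Kerr}, Comm. Math. Phys. \textbf{356} (2017), 1155--1250.

\bibitem{CDK} P.~T. Chru\'sciel, E.~Delay and P.~Klinger, \emph{Non-singular spacetimes with a negative cosmological constant: IV. Stationary black hole solutions with matter fields}, Class. Quantum Grav. \textbf{35} (2018), 035007.

\bibitem{CN} P.~T. Chru\'sciel and G.~Nagy, \emph{The mass of spacelike hypersurfaces in asymptotically anti-de Sitter space-times}, Adv. Theor. Math. Phys. \textbf{5} (2001), 697--754.

\bibitem{dHSS} S.~de Haro, K.~Skenderis and S.~N. Solodukhin, \emph{Holographic reconstruction of spacetime and renormalization in the AdS/CFT correspondence}, Comm. Math. Phys. \textbf{217} (2001), 595--622.

\bibitem{DHS} \'O.~J.~C. Dias, G.~T. Horowitz and J.~E. Santos, \emph{Black holes with only one Killing field}, JHEP \textbf{07} (2011), 115.

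\bibitem{DSW} \'O.~J.~C. Dias, J.~E. Santos and B.~Way, \emph{Black holes with a single Killing vector field: black resonators}, JHEP \textbf{12} (2015), 171.

\bibitem{Dold} D.~Dold, \emph{Unstable mode solutions to the Klein--Gordon equation in Kerr--anti-de Sitter spacetimes}, Comm. Math. Phys. \textbf{350} (2017), 639--697.

\bibitem{G1} O.~Gannot, \emph{A global definition of quasinormal modes for Kerr--AdS black holes}, arXiv:1407.6686.

\bibitem{G2} O.~Gannot, \emph{Existence of quasinormal modes for Kerr--AdS black holes}, Ann. Henri Poincar\'e \textbf{18} (2017), 2757--2788.

\bibitem{Graf} O.~Graf, \emph{Stationary gravitational modes on Kerr--anti-de Sitter spacetimes}, arXiv:2506.18524.

\bibitem{GH} O.~Graf and G.~Holzegel, \emph{Mode stability results for the Teukolsky equations on Kerr--anti-de Sitter spacetimes}, Class. Quantum Grav. \textbf{40} (2023), 045003; arXiv:2205.02801.

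\bibitem{GHIW} S.~R. Green, S.~Hollands, A.~Ishibashi and R.~M. Wald, \emph{Superradiant instabilities of asymptotically anti-de Sitter black holes}, Class. Quantum Grav. \textbf{33} (2016), 125022.

\bibitem{HR} S.~W. Hawking and H.~S. Reall, \emph{Charged and rotating AdS black holes and their CFT duals}, Phys. Rev. D \textbf{61} (2000), 024014.

\bibitem{HT} M.~Henneaux and C.~Teitelboim, \emph{Asymptotically anti-de Sitter spaces}, Comm. Math. Phys. \textbf{98} (1985), 391--424.

\bibitem{HeR} C.~A.~R. Herdeiro and E.~Radu, \emph{Kerr black holes with scalar hair}, Phys. Rev. Lett. \textbf{112} (2014), 221101.

\bibitem{HS} G.~Holzegel and J.~Smulevici, \emph{Quasimodes and a lower bound on the uniform energy decay rate for Kerr--AdS spacetimes}, Anal. PDE \textbf{7} (2014), 1057--1090.

\bibitem{HuS} L.~P. Hughston and P.~Sommers, \emph{The symmetries of Kerr black holes}, Comm. Math. Phys. \textbf{33} (1973), 129--133.

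\bibitem{IW} V.~Iyer and R.~M. Wald, \emph{Some properties of the Noether charge and a proposal for dynamical black hole entropy}, Phys. Rev. D \textbf{50} (1994), 846--864.

\bibitem{GG} S.~Kim, S.~Kundu, E.~Lee, J.~Lee, S.~Minwalla and C.~Patel, \emph{`Grey Galaxies' as an endpoint of the Kerr--AdS superradiant instability}, JHEP \textbf{11} (2023), 024; arXiv:2305.08922.

\bibitem{Lee} J.~M. Lee, \emph{Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. \textbf{183} (2006), no.~864.

\bibitem{Maz} R.~Mazzeo, \emph{Elliptic theory of differential edge operators I}, Comm. Partial Differential Equations \textbf{16} (1991), 1615--1664.

\bibitem{NSW} B.~E. Niehoff, J.~E. Santos and B.~Way, \emph{Towards a violation of cosmic censorship}, Class. Quantum Grav. \textbf{33} (2016), 185012.

\bibitem{Sik} S.~T.~C. Siklos, \emph{Lobatchevski plane gravitational waves}, in Galaxies, Axisymmetric Systems and Relativity, Cambridge University Press, 1985, 247--274.

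\bibitem{Wald} R.~M. Wald, \emph{On perturbations of a Kerr black hole}, J. Math. Phys. \textbf{14} (1973), 1453--1461.

\bibitem{WP} M.~Walker and R.~Penrose, \emph{On quadratic first integrals of the geodesic equations for type $\{22\}$ spacetimes}, Comm. Math. Phys. \textbf{18} (1970), 265--274.

\bibitem{Zh} W.~Zheng, \emph{Asymptotically anti-de Sitter spherically symmetric hairy black holes}, arXiv:2410.04758.

\end{thebibliography}

\end{document}
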